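# Positive scalar curvature and the least normal curvature of a closed manifold in the unit ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** The normal curvature of a submanifold of Euclidean space is the largest first Frenet curvature of its geodesics. It bounds the injectivity radius from below, and this bound is sharp on the Stiefel manifold. Gromov asked how small the normal curvature can be when a given closed $n$-manifold is immersed in a unit ball of arbitrary dimension. We prove that the infimum is smaller than $\sqrt{3n/(n+2)}$ if the manifold carries a metric of positive scalar curvature, and that it equals this number otherwise. The embeddings are built from high-frequency waves that travel along long geodesic segments without self-intersections.

**MSC codes.** 53C42, 53C21, 53A07, 53C22, 58J40

## 1. Introduction

The geodesics of a submanifold of $\mathbb R^N$ are space curves, and their Frenet curvatures control the intrinsic geometry. Zimmermann and Stoye [20] showed that the geodesics of the Stiefel manifold $St(m,p)$ under the Euclidean metric have first Frenet curvature at most $1$, and deduced that the injectivity radius is $\pi$. Other Stiefel metrics are treated in [1, 18]. The underlying principle is general. If all geodesics of a closed submanifold have first Frenet curvature at most $\kappa$, then its injectivity radius is at least $\pi/\kappa$ [2].

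Such a bound has to be measured against the size of the submanifold. For instance, after $St(m,p)$ is shrunk into the unit ball, the bound $1$ becomes $\sqrt p$. How far can it be lowered by a better embedding, for this or any other manifold? For an immersion $f$ of a closed manifold $\mathcal M$ of dimension $n\ge2$, let $\kappa(f)$ be the largest first Frenet curvature of a geodesic, and set

$$
\kappa(\mathcal M)=\inf\{\kappa(f)\mid f:\mathcal M\to\mathbb R^N \text{ immersion},\ |f|\le1,\ N\in\mathbb N\},
\qquad \tau_n=\sqrt{\frac{3n}{n+2}}.
$$

The problem of finding $\kappa(\mathcal M)$ is due to Gromov [7, 8]. He showed that $\kappa(\mathcal M)<\sqrt3$ for every $\mathcal M$, and he constructed tori with $\kappa(f)=\tau_n$. Petrunin [13] proved that these tori are optimal. His argument shows that $\kappa(\mathcal M)<\tau_n$ forces $\mathcal M$ to carry a metric of positive scalar curvature. Further exact values are known for special manifolds, among them the projective planes [14] and $S^{n-1}\times S^1$ [5].

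In this work, we prove that scalar curvature is the only obstruction (Theorem 3.8):

$$
\kappa(\mathcal M)<\tau_n\ \text{ if $\mathcal M$ carries a metric of positive scalar curvature},
\qquad \kappa(\mathcal M)=\tau_n\ \text{ otherwise}.
$$

Thus the existence of a metric of positive scalar curvature is equivalent to an elementary condition on space curves. Moreover, Gromov's problem is solved for every manifold without such a metric. The main new assertion is the strict inequality. The bound $\kappa(\mathcal M)\le\tau_n$ is much easier and may be known to experts.

The idea is to imitate the minimal immersions of round spheres by spherical harmonics [4]. We map $\mathcal M$ into a unit sphere by waves of frequency $1/h$. Scalar curvature then lowers $\kappa(f)^2$ by a term of order $h^2$. Localizing the waves at a scale $T$ raises it by a term of order $h^2/T^2$. So the waves must travel for a long time, and they must not interfere with themselves. In dimension $n\ge3$, a small change of the metric makes this possible.

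Spectral embeddings go back to Bérard, Besson and Gallot [3], and Wang and Zhu [19] correct them order by order. The role of geodesic loops in narrow spectral windows is known from [6, 16]. Our Lemma 3.1 is modelled on a genericity theorem for loops in [16].

**Organisation of the paper.** Section 2 recalls the Gauss equation, Petrunin's obstruction and the required facts on waves. Section 3 constructs the embeddings and proves the main results. Section 4 lists the questions that remain.

**Notation.** Throughout, $\mathcal M$ is smooth, closed and connected, of dimension $n\ge2$.

| Symbol | Meaning |
|---|---|
| $g_f$, $\mathrm{II}$, $H$ | induced metric, second fundamental form of $f$, and $H=\operatorname{tr}\mathrm{II}$ |
| $\mathrm{Ric}$, $\mathrm{scal}$ | Ricci and scalar curvature |
| $\Delta$ | Laplace–Beltrami operator, $\Delta\le0$ |
| $\varphi_t$, $\gamma_\rho(t)$ | geodesic flow on $T^*\mathcal M$, and base point of $\varphi_t(\rho)$ |
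| $\operatorname{av}$ | average over the unit sphere of a tangent or cotangent space |
| $O(h^k)$ | bounded by $Ch^k$, uniformly on $\mathcal M$, with $C$ independent of $h$ |
| $O_\infty(h^k)$ | a tensor field that is $O(h^k)$ together with each of its derivatives |

## 2. Background

### 2.1. Normal curvature and the Gauss equation

Let $f$ be an immersion into a Euclidean or Hilbert space. A geodesic with unit velocity $v$ has acceleration $\mathrm{II}(v,v)$. Hence $\kappa(f)=\max_{|v|=1}|\mathrm{II}(v,v)|$.

Let $\Delta_v$ be the Laplacian on a tangent space with orthonormal basis $e_i$. The Gauss equation gives $\mathrm{Ric}(v,v)=\langle H,\mathrm{II}(v,v)\rangle-\sum_i|\mathrm{II}(v,e_i)|^2$. Therefore

$$
\Delta_v|\mathrm{II}(v,v)|^2=4\langle H,\mathrm{II}(v,v)\rangle+8\sum_i|\mathrm{II}(v,e_i)|^2
=12\langle H,\mathrm{II}(v,v)\rangle-8\,\mathrm{Ric}(v,v).
$$

A quartic form $Q$ has the average $\Delta_v^2Q/(8n(n+2))$. This yields the formula of [13],

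$$
\mu:=\operatorname{av}|\mathrm{II}(v,v)|^2=\frac{3|H|^2-2\,\mathrm{scal}}{n(n+2)}. \tag{2.1}
$$

If $|f|\equiv1$, then $\langle f,\mathrm{II}(v,v)\rangle=-|v|^2$, and $H_0=H+nf$ is orthogonal to $f$. The two identities become

$$
\Delta_v\big(|\mathrm{II}(v,v)|^2-\tau_n^2|v|^4\big)=12\langle H_0,\mathrm{II}(v,v)\rangle-8\,\mathrm{Ric}(v,v), \tag{2.2}
$$

$$
\mu=\tau_n^2+\frac{3|H_0|^2-2\,\mathrm{scal}}{n(n+2)}. \tag{2.3}
$$

The following obstruction is stated for tori in [13]. We include a version of the proof. The superscripts $\top$ and $\perp$ denote tangential and normal parts.

**Theorem 2.1** (Petrunin). *Let $|f|\le1$ and $\kappa(f)\le2$, and put $\psi=-\frac{3n}{4(n-1)}|f|^2$. The scalar curvature $\mathrm{scal}'$ of $e^{2\psi}g_f$ satisfies*

$$
e^{2\psi}\mathrm{scal}'\ \ge\ \tfrac32|H+nf^\perp|^2+\tfrac{n(n+2)}2(\tau_n^2-\mu)+\tfrac{3n^2}4(1-|f|^2). \tag{2.4}
$$

*In particular, $\kappa(f)<\tau_n$ implies $\mathrm{scal}'>0$.*

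*Proof.* Along a unit-speed geodesic, $u=1-|f|^2$ satisfies $u\ge0$ and $u''\le-2+2\kappa(f)\le2$. So $u(0)+tu'(0)+t^2\ge0$ for all $t$, and $u'(0)^2\le4u(0)$. This means $|f^\top|^2\le1-|f|^2$.

Insert $\Delta|f|^2=2n+2\langle H,f^\perp\rangle$, $\nabla|f|^2=2f^\top$ and (2.1) into

$$
e^{2\psi}\mathrm{scal}'=\mathrm{scal}-2(n-1)\Delta\psi-(n-1)(n-2)|\nabla\psi|^2 .
$$

The last term is at least $-\frac94n^2|f^\top|^2$. Completing the square gives

$$
e^{2\psi}\mathrm{scal}'\ge\tfrac32|H+nf^\perp|^2+\tfrac{n(n+2)}2(\tau_n^2-\mu)+\tfrac{3n^2}2\big(1-|f|^2-\tfrac12|f^\top|^2\big),
$$

and (2.4) follows. $\square$

### 2.2. Waves and the geodesic flow

Fix a metric $g$ on $\mathcal M$. For small $h>0$, let

$$
U(t)=\exp\Big(\frac{it}{2h}(h^2\Delta+1)\Big),\qquad e(x,\xi)=\tfrac12(|\xi|^2-1).
$$

Let $\Psi$ be the class of compactly microlocalized semiclassical pseudodifferential operators. Principal symbols $\sigma(A)$ are understood modulo $O_\infty(h)$, and kernels refer to the Riemannian volume. An operator is *negligible* if its kernel is $O_\infty(h^k)$ for every $k$.

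We use three standard facts; see [21, Chapters 10, 11, 14, 15]. They hold uniformly for smooth compact families and bounded times.

**(F1) Calculus.** There is a linear map $\mathrm{Op}_h:C_c^\infty(T^*\mathcal M)\to\Psi$ such that $\mathrm{Op}_h(b)$ has a smooth kernel, principal symbol $b$, and microsupport in $\operatorname{supp}b$. The class $\Psi$ is closed under adjoints, products, and composition with semiclassical differential operators. Under products, principal symbols multiply and microsupports intersect. An operator with empty microsupport is negligible, also after composition with $U(t)$.

**(F2) Egorov's theorem.** If $A\in\Psi$, then $U(t)AU(-t)\in\Psi$. Its principal symbol is $\sigma(A)\circ\varphi_{-t}$, and its microsupport is the image of that of $A$ under $\varphi_t$.

**(F3) Short-time parametrix.** Let $A\in\Psi$ have microsupport away from $\xi=0$, and let $|t|$ be small. In local coordinates and up to a negligible term, the kernel of $U(t)A$ is

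$$
(2\pi h)^{-n}\int e^{i(S(t,x,\xi)-y\cdot\xi)/h}\,\alpha(t,x,y,\xi;h)\,d\xi .
$$

Here $\partial_tS+e(x,\partial_xS)=0$ and $S(0,x,\xi)=x\cdot\xi$. The amplitude is bounded in $C^\infty$, its $\xi$-support lies in a compact subset of $\{\xi\ne0\}$, and $\alpha(0,x,x,\xi;h)=\sigma(A)(x,\xi)/\sqrt{\det g(x)}+O_\infty(h)$.

## 3. Main results

By (2.3), we need an immersion into the unit sphere for which two errors are small compared with the scalar curvature. These are $|H_0|^2$ and the dependence of $|\mathrm{II}(v,v)|^2$ on the direction $v$. We first remove almost all self-intersections of geodesics. We then construct maps that almost solve the Helmholtz equation, and correct them so that both errors become small.

Call a metric *almost loop-free* if, at every point $x$, the geodesic $\gamma_v:\mathbb R\to\mathcal M$ is injective for almost every initial direction $v$. No exceptional points $x$ are allowed, because the curvature bound that we want is pointwise.

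**Lemma 3.1.** *If $n\ge3$, every smooth metric $g_0$ on $\mathcal M$ is a $C^\infty$-limit of almost loop-free metrics.*

*Proof.* Choose functions $u_j$ with $\|u_j\|_{C^j}\le2^{-j}$ whose span is dense in $C^\infty(\mathcal M)$. For $\theta\in\ell^2$, put $u_\theta=\sum\theta_ju_j$ and $g_\theta=e^{2u_\theta}g_0$. The map $\theta\mapsto u_\theta$ is bounded into every $C^k$, so geodesics depend smoothly on $\theta$.

*Step 1: configurations.* A configuration $c$ consists of a point $x$, four $g_0$-unit vectors $v_1,\dots,v_4$ at $x$, and real numbers $s_i,t_i$ for $i=1,\dots,4$. The configurations form a manifold of dimension $n+4(n-1)+8=5n+4$.

Let $\gamma_i$ be the $g_\theta$-geodesic with initial velocity $v_i$. Let $I_i$ be the smallest closed interval containing $0,s_i,t_i$. Call $(\theta,c)$ *separated* if for each $i$ there is a time $t_i^*$ with the following properties:

1. $t_i^*$ lies strictly between $0$ and $t_i$, and outside the closed interval between $0$ and $s_i$.
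2. $\gamma_j(t)\ne\gamma_i(t_i^*)$ whenever $t\in I_j$ and $(j,t)\ne(i,t_i^*)$.
3. The times $t_i^*$ and $t_i$ are not conjugate along $\gamma_i$.

This is an open condition, since the arcs are compact and immersed.

*Step 2: transversality.* We claim that on the separated set the map

$$
(\theta,c)\mapsto\big(\gamma_i(s_i),\gamma_i(t_i)\big)_{i=1}^4\in(\mathcal M\times\mathcal M)^4
$$

is transversal to the product of the four diagonals.

Fix $i$. A small ball around $\gamma_i(t_i^*)$ meets the four arcs only in a short subarc of $\gamma_i$. Let $Y$ be a normal field supported in the interior of that subarc. Choose a function $u$, supported in the ball, that vanishes on the subarc and has gradient $Y$ there.

Vary the conformal factor in the direction $u$. Of the eight points, only $\gamma_i(t_i)$ moves. Its velocity is $J(t_i)$, where

$$
J''+R(J,\dot\gamma_i)\dot\gamma_i=|\dot\gamma_i|^2Y,\qquad J(0)=J'(0)=0 .
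$$

Let $Y$ concentrate at $t_i^*$. Then $J(t_i)$ approximates the value at $t_i$ of any prescribed normal Jacobi field that vanishes at $t_i^*$. By property 3, the vectors $J(t_i)$ therefore fill the normal space. Varying $t_i$ supplies the tangent direction.

The span of the $u_j$ is dense and the target is finite-dimensional. So the same velocities are obtained by varying $\theta$, which proves the claim.

By the Sard–Smale theorem [15], there is a dense set of $\theta$ for which the separated configurations with $\gamma_i(s_i)=\gamma_i(t_i)$ for all $i$ form a manifold $Z$ of dimension $(5n+4)-4n=n+4$, possibly empty. Fix such a $\theta$. The projection of $Z$ to the variables $(x,v_1,\dots,v_4)$ has Hausdorff dimension at most $n+4$, and $n+4<4(n-1)$. Hence, for every $x$, it meets the space of quadruples of directions at $x$ in a null set.

*Step 3: conclusion.* Suppose that at some $x$ the set $\mathcal B$ of directions with non-injective geodesic has positive measure. A given geodesic passes through $x$ in at most countably many directions. So almost every quadruple in $\mathcal B^4$ gives four geometrically distinct geodesics.

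Take such a quadruple. If $\gamma_i$ is periodic, let $s_i=0$ and let $t_i$ be its least period. Otherwise choose $s_i\ne t_i$ with $|s_i|\le|t_i|$ and $\gamma_i(s_i)=\gamma_i(t_i)$. The arcs $\gamma_i|_{I_i}$ then have only finitely many intersections and self-intersections. Thus properties 1–3 hold for suitable $t_i^*$ near $t_i$.

It follows that almost all of $\mathcal B^4$ lies in the projection of $Z$. This contradicts Step 2, so $g_\theta$ is almost loop-free. $\square$

We now superpose waves. Let $b\in C_c^\infty(\mathbb R\times(T^*\mathcal M\setminus0))$ be real. One may think of $b(t,\rho)$ as the amplitude at time $t$ of a beam that follows $\gamma_\rho$. We require that no beam meets itself:

$$
(s,\rho),(t,\rho)\in\operatorname{supp}b,\quad s\ne t\quad\Longrightarrow\quad\gamma_\rho(s)\ne\gamma_\rho(t). \tag{3.1}
$$

With $B(t)=\mathrm{Op}_h(b(t,\cdot))$, define

$$
W=\int U(t)B(t)\,dt,\qquad
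F_b(x)=\Big(\frac{(2\pi h)^{n-1}}{|S^{n-1}|}\Big)^{1/2}W(x,\cdot),\qquad
[b](\rho)=\int b(t,\varphi_{-t}\rho)^2\,dt .
$$

Then $F_b$ is a smooth map from $\mathcal M$ to $L^2(\mathcal M;\mathbb C)$.

**Lemma 3.2.** *Assume (3.1). If $D_1,D_2$ are semiclassical differential operators with principal symbols $d_1,d_2$, then*

$$
\langle D_1F_b(x),D_2F_b(x)\rangle_{L^2}=\operatorname{av}_{S_x^*\mathcal M}\big(d_1\overline{d_2}\,[b]\big)+O_\infty(h). \tag{3.2}
$$

*Moreover, $(h^2\Delta+1)F_b=2ih\,F_{\partial_tb}$.*

*Proof.* The last identity follows from $(h^2\Delta+1)U(t)=-2ih\,\partial_tU(t)$ by integration by parts.

Up to the normalizing factor, the left side of (3.2) is the value at $(x,x)$ of the kernel of

$$
D_1WW^*D_2^*=\int U(t)C(t)\,dt,
$$

where

$$
C(t)=U(-t)D_1U(t)\Big(\int U(s)B(s+t)B(s)^*U(-s)\,ds\Big)D_2^* .
$$

By (F1) and (F2), $C(t)$ is a smooth family in $\Psi$ that vanishes for large $|t|$, and $\sigma(C(0))=d_1\overline{d_2}\,[b]$. The family is microsupported in the compact set

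$$
\Sigma=\{(t,\varphi_s\rho)\mid (s,\rho),(s+t,\rho)\in\operatorname{supp}b\}.
$$

Split the $t$-integral with a smooth cutoff that equals $1$ near $t=0$ and has small support.

On the part of $\Sigma$ away from $t=0$, condition (3.1) and compactness bound the distance between $\gamma_{\rho}(0)$ and $\gamma_{\rho}(t)$ from below. Thus, if $\zeta\in C^\infty(\mathcal M)$ has support of small diameter, $U(-t)\zeta U(t)C(t)\zeta$ has empty microsupport. So $\zeta U(t)C(t)\zeta$ is negligible. These times contribute $O_\infty(h^k)$ on the diagonal, for every $k$.

Near $t=0$, apply (F3). For $y=x$, the phase equals $-tq(t,x,\xi)$ with $q$ smooth and $q(0,x,\xi)=e(x,\xi)$. For small $t$, we can use $q$ as the radial variable in $\xi$. After integration over the angular variables, the contribution is

$$
(2\pi h)^{-n}\iint e^{-itq/h}\,\tilde\alpha(t,q,x;h)\,dt\,dq=(2\pi h)^{1-n}\big(\tilde\alpha(0,0,x;h)+O_\infty(h)\big).
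$$

Here $\tilde\alpha$ is bounded in $C^\infty$, with support in a fixed compact set of $(t,q)$. The phase no longer depends on $x$, so the error estimate holds for all $x$-derivatives. Finally, $\tilde\alpha(0,0,x;h)=\int_{S_x^*\mathcal M}\sigma(C(0))+O_\infty(h)$, which gives (3.2). $\square$

**Definition 3.3.** A *wave family* on $(\mathcal M,g)$ is a family $F=F_h$ of smooth maps into a separable real Hilbert space such that, for all $j,l\ge0$,

$$
\langle(h\nabla)^jF,(h\nabla)^lF\rangle=\operatorname{Re}\operatorname{av}_\xi\big((i\xi)^{\otimes j}\otimes(-i\xi)^{\otimes l}\big)+O_\infty(h), \tag{3.3}
$$

$$
(h\nabla)^j(h^2\Delta+1)F=O(h). \tag{3.4}
$$

Its *width* is $w(F)=\limsup_{h\to0}h^{-1}\max_{\mathcal M}|(h^2\Delta+1)F|$.

**Lemma 3.4.** *Every metric on $\mathcal M$ has a wave family. An almost loop-free metric has wave families of arbitrarily small width.*

*Proof.* Fix $\chi\in C_c^\infty(-1,1)$ with $\int\chi^2=1$. Put $c^2=\int\chi'^2$ and $\chi_T(t)=T^{-1/2}\chi(t/T)$. Fix $\delta>0$ such that $4\delta$ is less than the injectivity radius.

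Let $0<\eta<1$ and $T>0$. Let $\mathcal G\subset T^*\mathcal M\setminus0$ be the open set of all $\rho$ for which $\gamma_\rho$ is injective on $[-T,T]$. For $a\in C_c^\infty(\mathcal G)$ with $0\le a\le1$, define

$$
A(\rho)=\int\chi_T(t)^2a(\varphi_{-t}\rho)^2\,dt,\qquad \beta=\sqrt{1-(1-\eta)A}\ \ge\sqrt\eta .
$$

Choose $\vartheta\in C_c^\infty(\frac12,2)$ with $\vartheta(1)=1$. We use long beams in the directions of $\mathcal G$ and fill up with short beams:

$$
b_1(t,\rho)=\sqrt{1-\eta}\,\chi_T(t)a(\rho),\qquad b_2(t,\rho)=\chi_\delta(t)\vartheta(|\rho|)\beta(\varphi_t\rho).
$$

Both functions, and hence their $t$-derivatives, satisfy (3.1). On unit covectors,

$$
[b_1]+[b_2]=(1-\eta)A+\beta^2=1 .
$$

By Lemma 3.2, $F=(F_{b_1},F_{b_2})$ is a wave family for the real part of the inner product. Taking $a=0$ proves the first claim. The same lemma gives

$$
w(F)^2=4\max_x\operatorname{av}_{S_x^*\mathcal M}\big([\partial_tb_1]+[\partial_tb_2]\big).
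$$

Let a dot denote differentiation along the flow. We have $|\dot A|\le\int|(\chi_T^2)'|\le2c/T$, and therefore $\dot\beta^2\le c^2/(\eta T^2)$. Since $\int\chi_\delta\chi_\delta'=0$, we obtain on unit covectors

$$
[\partial_tb_1]\le\frac{c^2}{T^2},\qquad
[\partial_tb_2]=\frac{c^2\beta^2}{\delta^2}+\dot\beta^2\le\frac{c^2\beta^2}{\delta^2}+\frac{c^2}{\eta T^2}.
$$

Now let the metric be almost loop-free, and let $a$ run through a sequence that increases to the indicator function of $\mathcal G$. For every $x$, the whole orbit of almost every $\rho\in S_x^*\mathcal M$ lies in $\mathcal G$. So the continuous functions $x\mapsto\operatorname{av}_{S_x^*\mathcal M}A$ increase to $1$ at every point. By Dini's theorem, the convergence is uniform.

Choose $a$ with $\operatorname{av}A\ge1-\eta$ everywhere. Then $\operatorname{av}\beta^2\le2\eta$, and

$$
w(F)^2\le4c^2\Big(\frac1{T^2}+\frac{2\eta}{\delta^2}+\frac1{\eta T^2}\Big).
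$$

This is arbitrarily small if we first choose $\eta$ small and then $T$ large. $\square$

For a wave family $F$ and $v\in T_x\mathcal M$, put

$$
G(v)=|h\nabla_vF|^2,\qquad Q(v)=|h^2\nabla^2F(v,v)|^2 .
$$

By (3.3), up to errors $O_\infty(h)$ we have $|F|^2=1$, $G(v)=|v|^2/n$ and $Q(v)=3|v|^4/(n(n+2))$. Hence $Q-\tau_n^2G^2=O_\infty(h)$. Scalar curvature enters only at order $h^2$, so the dependence on the direction must be removed to a higher order.

**Lemma 3.5.** *Every wave family can be replaced by one of the same width that satisfies*

$$
|F|\equiv1,\qquad Q(v)-\tau_n^2G(v)^2=\nu\,|v|^4+O(h^3)|v|^4,
$$

*where $\nu=\nu_h$ is a function on $\mathcal M$.*

*Proof.* Let $k\ge1$, and let $q_0,q_2,q_4$ be real symmetric tensor fields of orders $0,2,4$ that are $O_\infty(h^k)$. Put

$$
D=q_0-q_2\cdot(h\nabla)^2+q_4\cdot(h\nabla)^4,\qquad q(\xi)=q_0+q_2(\xi)+q_4(\xi).
$$

In the Leibniz rule, each derivative that falls on a coefficient comes with a factor $h$. So, by (3.3), replacing $F$ by $F+DF$ changes the left side of (3.3) by

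$$
2\operatorname{Re}\operatorname{av}_\xi\big(q(\xi)\,(i\xi)^{\otimes j}\otimes(-i\xi)^{\otimes l}\big)+O_\infty(h^{k+1}). \tag{3.5}
$$

The commutator $[h^2\Delta,D]$ is a polynomial in $h\nabla$ with coefficients $O_\infty(h^{k+1})$. Thus

$$
(h^2\Delta+1)DF=D(h^2\Delta+1)F+[h^2\Delta,D]F
$$

is $O(h^{k+1})$, and so are its $h\nabla$-derivatives. Hence $F+DF$ is a wave family of the same width. In particular, with $D=|F|^{-1}-1$ we may assume $|F|\equiv1$.

Write uniquely

$$
Q-\tau_n^2G^2=\nu|v|^4+|v|^2Z_2(v)+Z_4(v),
$$

where $Z_j$ is a harmonic homogeneous polynomial of degree $j$ in $v$. Suppose $Z_2,Z_4=O_\infty(h^k)$. This holds initially with $k=1$.

Take $q_0=0$ and harmonic $q_2,q_4$. Then $\operatorname{av}q=0$, and integration over the sphere gives

$$
\operatorname{av}_\xi\big(q(\xi)(\xi\cdot v)^2\big)=\frac{2q_2(v)}{n(n+2)},
$$

$$
\operatorname{av}_\xi\big(q(\xi)(\xi\cdot v)^4\big)=\frac{12|v|^2q_2(v)}{n(n+2)(n+4)}+\frac{24q_4(v)}{n(n+2)(n+4)(n+6)} .
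$$

By (3.5), passing to $F+DF$ changes $Q-\tau_n^2G^2$ by

$$
-\frac{48\,|v|^2q_2(v)}{n(n+2)^2(n+4)}+\frac{48\,q_4(v)}{n(n+2)(n+4)(n+6)}+O_\infty(h^{k+1}).
$$

Both coefficients are nonzero. We may therefore choose $q_2,q_4=O_\infty(h^k)$ so as to cancel $Z_2$ and $Z_4$ up to $O_\infty(h^{k+1})$.

Since $\operatorname{av}q=0$, we have $|F+DF|=1+O_\infty(h^{k+1})$. Renormalizing to unit length thus changes $G$ and $Q$ only by $O_\infty(h^{k+1})$. Carrying out this step for $k=1$ and then for $k=2$ proves the lemma. $\square$

**Lemma 3.6.** *Let $(\mathcal M,g)$ have a wave family of width $w$, and let $\varepsilon>0$ and $\ell\in\mathbb N$. For all sufficiently small $r>0$, there is a smooth embedding $f$ of $\mathcal M$ into the sphere of radius $r$ in some $\mathbb R^N$ such that $\|g_f-g\|_{C^\ell}<\varepsilon$ and*

$$
-\varepsilon<|\mathrm{II}(v,v)|^2-\frac{\tau_n^2}{r^2}+\frac{2\,\mathrm{scal}_g(x)}{n(n+2)}<w^2+\varepsilon
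$$

*for all $x\in\mathcal M$ and all $g_f$-unit vectors $v$ at $x$.*

*Proof.* Take $F$ as in Lemma 3.5. Its induced metric is $g_F=h^{-2}G$, with $G=g/n+O_\infty(h)$. So $F$ is an immersion for small $h$, and

$$
\mathrm{scal}_{g_F}=O(h^2),\qquad \mathrm{Ric}_{g_F}(v,v)=O(h^2)\quad\text{for $g_F$-unit }v .
$$

The Levi-Civita connections of $g_F$ and $g$ differ by $O(h)$, and $\nabla F=O(h^{-1})$. Hence the tangential part of $h^2\nabla^2F$ is $O(h^2)$. Its normal part is $h^2\mathrm{II}$. For $g$-unit $v$, this gives

$$
h^2\mathrm{II}(v,v)=h^2\nabla^2F(v,v)+O(h^2),\qquad |h^2\mathrm{II}(v,v)|^2=Q(v)+O(h^4). \tag{3.6}
$$

In a $g$-orthonormal frame, write $G^{ij}=n\delta^{ij}+E^{ij}$ with $E=O(h)$. Taking the trace in (3.6), we find

$$
H_0=n(h^2\Delta+1)F+E^{ij}h^2\mathrm{II}_{ij}+O(h^2). \tag{3.7}
$$

In particular $H_0=O(h)$, and (2.3) gives $\mu=\tau_n^2+O(h^2)$.

By Lemma 3.5 and (3.6), every $g_F$-unit vector $v$ satisfies

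$$
|\mathrm{II}(v,v)|^2=\tau_n^2+n^2\nu\,(1+O(h))+O(h^3).
$$

Averaging over $v$ shows that $\nu=O(h^2)$. Consequently,

$$
|\mathrm{II}(v,v)|^2=\mu+O(h^3)=\tau_n^2+\frac{3|H_0|^2-2\,\mathrm{scal}_{g_F}}{n(n+2)}+O(h^3). \tag{3.8}
$$

It remains to bound $H_0$ by the width. By (3.8), the quartic form on the left of (2.2) is $O(h^2)$ on the $g_F$-unit sphere, and hence so is its Laplacian. The Ricci term in (2.2) is also $O(h^2)$. Therefore $\langle H_0,h^2\mathrm{II}_{ij}\rangle=O(h^2)$. Taking the inner product of (3.7) with $H_0$ now yields

$$
|H_0|^2\le n\,|H_0|\,|(h^2\Delta+1)F|+O(h^3),
$$

and thus $|H_0|\le(nw+o(1))h$ uniformly.

Put $r=\sqrt n\,h$ and $f=rF$. Then $g_f=g+O_\infty(h)$, and $r^{-2}\mathrm{scal}_{g_F}=\mathrm{scal}_g+O(h)$. Divide (3.8) by $r^2$. Since

$$
0\le\frac{3|H_0|^2}{n(n+2)r^2}\le\frac{3w^2}{n+2}+o(1),
$$

the required strict inequalities hold for small $r$.

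Fix such an $r$. The orthogonal projections of $f$ onto the first $N$ vectors of a Hilbert basis converge to $f$ in $C^\infty$, because $\mathcal M$ is compact. The same is true after rescaling them pointwise to length $r$. For $N\ge2n+2$, Whitney's theorem lets us perturb the resulting map into an embedding in the same sphere. The strict inequalities persist under these approximations. $\square$

**Theorem 3.7.** *Let $n\ge3$, let $g$ be any smooth metric on $\mathcal M$, and let $\varepsilon>0$ and $\ell\in\mathbb N$. For all sufficiently small $r>0$, there is a smooth embedding $f$ of $\mathcal M$ into a Euclidean sphere of radius $r$ such that $\|g_f-g\|_{C^\ell}<\varepsilon$ and*

$$
\Big|\,|\mathrm{II}(v,v)|^2-\frac{3n}{(n+2)\,r^2}+\frac{2\,\mathrm{scal}_g(x)}{n(n+2)}\Big|<\varepsilon
$$

*for all $x\in\mathcal M$ and all $g_f$-unit vectors $v$ at $x$.*

*Proof.* By Lemma 3.1, choose an almost loop-free metric that is within $\varepsilon/3$ of $g$ in $C^\ell$ and whose scalar curvature is within $\varepsilon/3$ of $\mathrm{scal}_g$. By Lemma 3.4, it has a wave family with $w^2<\varepsilon/3$. Apply Lemma 3.6 with $\varepsilon/3$ in place of $\varepsilon$. $\square$

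Both terms of this expansion are optimal. By (2.3), every immersion into a sphere of radius $r$ satisfies

$$
\mu\ge\frac{\tau_n^2}{r^2}-\frac{2\,\mathrm{scal}_{g_f}}{n(n+2)}
$$

at every point.

**Theorem 3.8.** *Let $\mathcal M$ be a closed connected manifold of dimension $n\ge2$. If $\mathcal M$ carries a metric of positive scalar curvature, then*

$$
\kappa(\mathcal M)<\sqrt{\frac{3n}{n+2}} .
$$

*Otherwise,*

$$
\kappa(\mathcal M)=\sqrt{\frac{3n}{n+2}} .
$$

*Both statements remain true if the infimum is restricted to embeddings into unit spheres.*

*Proof.* Take any metric on $\mathcal M$. Lemmas 3.4 and 3.6 give embeddings $f/r$ into unit spheres with $\kappa(f/r)^2\le\tau_n^2+O(r^2)$. Hence $\kappa(\mathcal M)\le\tau_n$. If $\mathcal M$ has no metric of positive scalar curvature, Theorem 2.1 gives equality.

Now suppose $\mathrm{scal}_g>0$ and $n\ge3$. Apply Theorem 3.7 with $\varepsilon=\min\mathrm{scal}_g/(n(n+2))$. Then

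$$
\kappa(f/r)^2\le\tau_n^2-\varepsilon r^2<\tau_n^2 .
$$

If $n=2$, positive scalar curvature means that $\mathcal M$ is $S^2$ or $\mathbb{RP}^2$. The round sphere has $\kappa(f)^2=1$. The Veronese surface in the unit sphere $S^4$ has $\kappa(f)^2=4/3$. Both values are less than $\tau_2^2=3/2$. $\square$

Every existence or non-existence theorem for positive scalar curvature now has a consequence for Gromov's problem.

**Corollary 3.9.**

1. *If $\mathcal M$ has a metric of nonpositive sectional curvature, then $\kappa(\mathcal M)=\tau_n$. In particular, every closed surface other than $S^2$ and $\mathbb{RP}^2$ has $\kappa(\mathcal M)=\sqrt{3/2}$.*
2. *If $\mathcal M$ is simply connected and $n\ge5$, then $\kappa(\mathcal M)=\tau_n$ precisely when $\mathcal M$ is spin with nonzero $\alpha$-invariant.*
3. *Suppose $\mathcal M$ has no metric of positive scalar curvature. Then $\kappa(\mathcal M)$ is attained if and only if $\mathcal M$ has a minimal immersion into a unit sphere with Ricci-flat induced metric and with $|\mathrm{II}(v,v)|$ constant on unit vectors.*

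*Proof.* The manifolds in the first statement have no metric of positive scalar curvature [10]. A simply connected closed manifold of dimension at least five has no such metric precisely when it is spin with nonzero $\alpha$-invariant [9, 11, 17]. So the first two statements follow from Theorem 3.8.

For the third, let $|f|\le1$ and $\kappa(f)=\tau_n$. Then $\mathrm{scal}'\ge0$ by (2.4). On a closed manifold without a metric of positive scalar curvature, every metric of nonnegative scalar curvature is Ricci-flat [12]. Thus all three terms on the right of (2.4) vanish. This gives $|f|\equiv1$, $H_0=0$ and $|\mathrm{II}(v,v)|\equiv\tau_n$. As $\psi$ is constant, $g_f$ is Ricci-flat. The converse follows from (2.3). $\square$

## 4. Summary and outlook

Every closed $n$-manifold embeds in a unit sphere so that its geodesics have first Frenet curvature at most $\sqrt{3n/(n+2)}+\varepsilon$. One can go below $\sqrt{3n/(n+2)}$ exactly when the manifold carries a metric of positive scalar curvature. For $n\ge3$, the construction approximates any prescribed metric, up to scale. The traceless Ricci tensor and the Weyl tensor then drop out of the normal curvature to the order at which scalar curvature appears.

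Three questions remain. The construction gives no bound on the ambient dimension, and it would be interesting to know whether a dimension depending only on $n$ suffices. We do not know whether Theorem 3.7 holds for surfaces, where self-intersections of geodesics survive perturbation. Finally, for manifolds of positive scalar curvature, including the Stiefel manifolds of higher rank, the size of the gap $\tau_n-\kappa(\mathcal M)$ is still to be determined.
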